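# The pro-ℓ birational anabelian theorem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an infinite finitely generated field of characteristic $p>0$, and $\ell\ne p$ a prime number. We prove that the Galois group of the maximal pro-$\ell$ extension of $F$ determines the perfect closure of $F$. More precisely, every isomorphism between two such groups comes from an isomorphism of fields, unique up to Frobenius twist. The transcendence degree is arbitrary, and $F$ need not contain the $\ell$-th roots of unity. A key step is to recover the addition of $F$ from its one-variable subfields by means of relations among cup products.

**Contents**

0. Introduction
1. Local correspondence
2. Recovering the Frobenius elements
3. The case of global fields
4. Recovering the one-variable subfields
5. Recovering the addition
6. Main results

## 0. Introduction

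For a field $F$, write $F^{(\ell)}$ for its maximal pro-$\ell$ extension and $\Pi_F$ for $\operatorname{Gal}(F^{(\ell)}/F)$. The purpose of this paper is to prove the following statement (Theorem 6.1).

> Let $F,F'$ be infinite finitely generated fields whose characteristics are positive and different from $\ell$. Then every isomorphism $\Pi_F\to\Pi_{F'}$ is induced by an isomorphism between the perfect closures of $F'^{(\ell)}$ and $F^{(\ell)}$, unique up to a power of Frobenius.

For absolute Galois groups, this is due to Uchida in transcendence degree one [Uchida] and to Pop in general [Pop1], [Pop2]. It is natural to ask how many primes are needed. In transcendence degree one, [Saïdi-Tamagawa] shows that a small set of primes can be discarded from the geometric part of the group. For number fields, [Karshon-Shusterman] treats the pro-$\ell$-by-cyclotomic quotient. Assuming the weak $\ell$-adic Schanuel conjecture, [Shimizu2] treats the maximal pro-$\ell$ quotient when $\ell=2$ or the field has a complex prime, and it announces an unconditional proof for fields containing $\mu_\ell$.

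Our main concern is transcendence degree at least two. There the closest results belong to Bogomolov's program, which reconstructs function fields over algebraically closed fields from pro-$\ell$ data ([Bogomolov-Tschinkel], [Pop3], and recently [OpenAI]). That program rests on Kummer theory and on the detection of valuations, and both use $\mu_\ell\subset F$. Without this assumption, $\Pi_F$ sees only one eigenspace of $F(\mu_\ell)^\times/\ell$, and the Steinberg relation does not restrict to it. We keep from Bogomolov's program the idea of using one-variable subfields, but we do not detect valuations in higher dimension. Fields of characteristic zero are not treated here.

The proof needs the case of global fields, which we establish in §§1–3. In §1, Neukirch's argument gives a correspondence between the places of norm $\equiv1\bmod\ell$. In §2, we show that it preserves Frobenius elements. For this we construct a local system with large pro-$\ell$ monodromy, and combine Lafforgue's theorem with the six exponentials theorem. In §3, we show that the correspondence is algebraic by reading characters of $\ell$-power order in characteristic $p$, an idea which goes back to [Carlitz].

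In §4, we characterize the quotients of $\Pi_F$ attached to one-variable subfields. Together with §3, this gives a bijection between the two fields. In §5, we find substitutes for the Steinberg relation by a dimension count, and deduce that the bijection is additive. In §6, we prove the main theorem and extend it to all $\ell$-closed Galois extensions.

## Notations

- We fix a prime number $\ell$. A *function field* is an infinite finitely generated field of positive characteristic different from $\ell$. It is *global* if its transcendence degree is one.
- Homomorphisms of profinite groups are continuous. Cohomology has coefficients $\mathbb F_\ell$ unless otherwise indicated.
- We write $M^{\rm pf}$ for the perfect closure of a field $M$ of characteristic $p$, and $\Phi$ for $x\mapsto x^p$. We set $\Omega_F=(F^{(\ell)})^{\rm pf}$.
- An isomorphism $\tau:\Omega_{F'}\to\Omega_F$ *induces* $\sigma:\Pi_F\to\Pi_{F'}$ if $g\tau=\tau\sigma(g)$ for all $g\in\Pi_F$. If $\sigma$ is an isomorphism and $F\subset L\subset F^{(\ell)}$, we write $L'$ for the corresponding extension of $F'$.
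- Let $\mathbb F_q$ be the constant field of $F$. We write $m$ for the order of $q$ modulo $\ell$, $R$ for a number of the form $q^{\ell^a}$, and $Q=R^m$. Thus $\mathbb F_Q=\mathbb F_R(\mu_\ell)$, and $k=\bigcup_R\mathbb F_R$ is the constant field of $F^{(\ell)}$.
- A place $v$ of a global function field $K$ is *visible* if its norm $Nv$ is $\equiv 1\bmod\ell$. We use the same word for the places $w$ of $K^{(\ell)}$ above it. We write $D_w\supset I_w$ for the decomposition and inertia groups in $\Pi_K$.

## 1. Local correspondence

In §§1–3, $K$ and $K'$ are global function fields. We use the Grunwald–Wang theorem in the following form: finitely many local characters of order dividing $\ell^n$ are the restrictions of one global character of order dividing $\ell^n$ ([NSW], Chapter IX, §2). For the analogue of this section over number fields, see [Shimizu2], §1.

**Lemma 1.1.**

1. If $w$ is visible, then $D_w\simeq I_w\rtimes\mathbb Z_\ell$, where $I_w\simeq\mathbb Z_\ell$ and Frobenius acts on $I_w$ by the norm of $w|_K$. Otherwise $I_w=1$ and $D_w\simeq\mathbb Z_\ell$.
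2. $D_{w_1}\cap D_{w_2}=1$ for $w_1\ne w_2$.
3. $\Pi_K$ is torsion free. Every closed subgroup of the form $\mathbb Z_\ell\rtimes\mathbb Z_\ell$ lies in $D_w$ for a visible $w$.
4. $\Pi_K$ has no nontrivial finitely generated closed normal subgroup.

*Proof.* By Grunwald–Wang for the finite layers of $K^{(\ell)}$, the group $D_w$ is the full local pro-$\ell$ Galois group. This gives (1).

Suppose $1\ne g\in D_{w_1}\cap D_{w_2}$. There is a finite layer $L$ fixed by $g$ which separates $w_1,w_2$ and has a class $\chi\in H^1(\Pi_L)$ with $\chi(g)\neq0$. A class equal to $\chi$ at $w_1$ and zero at $w_2$ gives a contradiction. This proves (2).

Let $H$ be a closed subgroup with fixed field $M$. Since $H^1(K^{(\ell)})=0$, the group $H^2(H)$ injects into $H^2(M)$, hence into $\operatorname{Br}M(\mu_\ell)$. By the Hasse principle, it injects into $\prod_wH^2(H\cap D_w)$. If $H$ is $\mathbb Z/\ell$ or a Poincaré group $\mathbb Z_\ell\rtimes\mathbb Z_\ell$, then $H^2(H)$ is nonzero and restricts to zero on every proper closed subgroup. Hence $H\subset D_w$ for some $w$, and (3) follows.

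Let $H\neq1$ be finitely generated and normal. Choose a finite Galois layer $L$ and $g\in H\setminus\Pi_L$. For $\chi\in H^1(\Pi_L)$, the class $g\chi-\chi$ depends only on $\chi|_{H\cap\Pi_L}$. So $g-1$ has finite rank. But Grunwald–Wang, applied above visible places which split completely in $L$, shows that its rank is infinite. ∎

**Proposition 1.2.** An isomorphism $\sigma:\Pi_K\to\Pi_{K'}$ determines a Galois-equivariant bijection $w\mapsto w'$ between visible places, with $\sigma(D_w)=D_{w'}$ and $\sigma(I_w)=I_{w'}$. There are $\nu_w\in\mathbb Z_\ell^\times$ such that
$$\sigma(\operatorname{Frob}_w)\equiv\operatorname{Frob}_{w'}^{\nu_w}\bmod I_{w'},\qquad N(w|_K)=N(w'|_{K'})^{\nu_w}.$$
The number $\nu_w$ does not change when $\sigma$ is restricted to an open subgroup.

*Proof.* Apply Lemma 1.1 to $\sigma$ and $\sigma^{-1}$. The subgroup $I_w$ is the centralizer in $D_w$ of its commutator subgroup, so it is preserved. The formula for norms comes from the action on inertia. Passing to an open subgroup raises both Frobenius elements to the same power. ∎

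## 2. Recovering the Frobenius elements

We use two theorems.

**(L)** ([Lafforgue], VI.9, VII.5, VII.6.) Over a global function field, irreducible finitely ramified $\ell$-adic representations with determinant of finite order correspond to cuspidal representations with central character of finite order, compatibly with the local correspondence. The Frobenius polynomials of such a representation have coefficients in one number field, and their roots have complex absolute value $1$. At each finite place of that field prime to the characteristic, there is an irreducible *companion* with the same Frobenius polynomials.

**(S)** ([Serre1].) Let $\alpha_1,\alpha_2,\alpha_3\in\overline{\mathbb Q}_\ell$ be multiplicatively independent algebraic principal units, and $\nu\in\mathbb Z_\ell$. If all the $\alpha_i^\nu$ are algebraic, then $\nu\in\mathbb Q$.

Our use of (S) follows [Serre2], Chapter III.

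**Proposition 2.1.** Let $p\ne\ell$. There is a finitely ramified representation $\rho_0:\Pi_{\mathbb F_p(t)}\to GL_\ell(\overline{\mathbb Q}_\ell)$, with determinant of finite order, whose geometric monodromy group has identity component $SL_\ell$.

*Proof.* We change a local type by a congruence, as in [Carayol]. Choose two visible places $a,b$ of $\mathbb F_p(t)$ and a cyclic extension of degree $\ell$ inert at both. For $v=a,b$, choose a character $\theta_v$ of $\mathbb F_{Nv^\ell}^\times$ of $\ell$-power order with $\theta_v^{Nv}\ne\theta_v$. By Grunwald–Wang, the extension has a character of $\ell$-power order given by $\theta_a,\theta_b$ on the local units. Its induction to $\mathbb F_p(t)$ has an $\ell$-group as image and is irreducible at $a$ and $b$. Let $\pi$ be the corresponding cuspidal representation.

Let $B$ be a division algebra of degree $\ell$ ramified exactly at $a,b$. As $\ell$ is prime, the Jacquet–Langlands correspondence [Badulescu-Roche] matches the automorphic representations of $B^\times$ of dimension $>1$ with the cuspidal representations of $GL_\ell$ which are square integrable at $a,b$. Locally, the irreducible representations of $B_v^\times$ containing the character $\theta_v$ of $\mathcal O_{B_v}^\times$ correspond to the parameters whose restriction to inertia is $\bigoplus_j\theta_v^{Nv^j}$ [Bushnell-Henniart].

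Fix an idele $z$ of nonzero degree killed by the central character of $\pi$. Fix a compact open subgroup $U=\prod U_v$ with $U_v=\mathcal O_{B_v}^\times$ at $a,b$, sufficiently small elsewhere, and pro-$p$ at some third place. Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_\ell$. For $\eta\in\{\theta_b,1\}$, let $S(\eta)$ be the module of $\mathcal O$-valued functions on $B^\times\backslash B_{\mathbb A}^\times/z^{\mathbb Z}$ which transform under $U$ by $\theta_a\otimes\eta$.

There are finitely many double cosets, and their stabilizers are $p$-groups. So $S(\theta_b)$ and $S(1)$ are finite free modules whose reductions agree, together with the unramified Hecke operators. By [Deligne-Serre], Lemme 6.11, some automorphic representation contributes to $S(1)$ and has Hecke eigenvalues congruent to those of $\pi$. Its component at $a$ has dimension $>1$, and its component at $b$ is a character. It therefore transfers to a cuspidal representation which is a twist of the Steinberg representation at $b$.

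Let $\rho_0$ be the associated Galois representation. Its semisimplified reduction is trivial, so its image is pro-$\ell$. The identity component $G$ of its geometric monodromy group is reductive and contains a regular unipotent element. Hence $G$ is an irreducible semisimple subgroup of $SL_\ell$.

Suppose $G\ne SL_\ell$. By Gabber's classification in prime dimension ([Katz], Theorem 1.6), $\ell$ is odd and $G$ preserves a nondegenerate bilinear form. Then $\rho_0^\vee$ is a twist of $\rho_0$. Restriction to inertia at $a$ gives $\theta_a^{(1+Na^j)(Na-1)}=1$ for some $j$. Since $1+Na^j\equiv2\bmod\ell$, this contradicts the choice of $\theta_a$. ∎

Fix a number field $E$ containing the coefficients of the Frobenius polynomials of $\rho_0$, so large that the companions are defined over its completions [Chin]. For $d\ge1$, let $\mathcal P_d$ be the set of Frobenius polynomials of $\rho_0$, relative to $\mathbb F_{p^{d\ell^a}}$, at unramified points $y\in\mathbb F_{p^{d\ell^a}}$, for all $a\geq0$.

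**Lemma 2.2.**

1. The ratios of two roots of a member of $\mathcal P_d$ generate a group of rank at least $2$.
2. Let $n\ne\ell$ be a prime. Some member of $\mathcal P_d$ has roots $\alpha_1,\dots,\alpha_\ell$ with the following properties, where $\beta_{ij}=\alpha_i/\alpha_j$. The number $\beta_{12}$ is not an $n$-th power in $E(\alpha_1,\dots,\alpha_\ell)$, and $\beta_{12}/\beta_{ij}$ is not a root of unity for $(i,j)\neq(1,2)$.

*Proof.* By [Larsen], Theorem 3.17, the following holds for all primes $r$ split completely in $E$, outside a set of density zero: the geometric image of a companion above $r$ has a reduction containing $SL_\ell(\mathbb F_r)$. Fix such an $r$ and take $a$ large. By the Chebotarev theorem, there is $c\in\mathbb F_r^\times$ such that the characteristic polynomial of every matrix of determinant $c$ is the reduction of a member of $\mathcal P_d$.

(1) The ratios have bounded degree over $\mathbb Q$. If their rank were at most $1$, Northcott's theorem would place them in a finitely generated group, hence in one number field. Take a large $r$ split completely in that field. A matrix of determinant $c$ with a ratio of eigenvalues outside $\mathbb F_r$ gives a contradiction.

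(2) The roots of unity in the splitting fields over $E$ of the members of $\mathcal P_d$ are killed by one integer $N_0$. Take a large $r\equiv1\bmod n$. Among the diagonal matrices $(t_1,\dots,t_\ell)$ of determinant $c$, at least half have $t_1/t_2\notin\mathbb F_r^{\times n}$. All but $O(r^{\ell-2})$ of them have distinct entries and satisfy $(t_1t_j/t_2t_i)^{N_0}\ne1$ for $(i,j)\ne(1,2)$. Choose a member of $\mathcal P_d$ reducing to the polynomial of a matrix with all these properties. By Hensel's lemma its splitting field embeds in $\mathbb Q_r$, and the assertions follow by reduction. ∎

**Proposition 2.3.** In Proposition 1.2, $\nu_w=1$ for all $w$. The constant fields of $K$ and $K'$ have the same order $q$, and $\sigma$ commutes with the projections to $\operatorname{Gal}(k/\mathbb F_q)=\mathbb Z_\ell$.

*Proof.* Write $N(w'|_{K'})=p^d$, and take a member of $\mathcal P_d$, attached to a point $y$. Choose a finite constant extension $L'\subset K'^{(\ell)}$ whose residue field at $w'$ is $\mathbb F_{p^{d\ell^a}}$, and a nonconstant $f\in L'$ with $f(w')=y$. Set $\rho'=f^*\rho_0$ and $\rho=\rho'\circ\sigma|_{\Pi_L}$. By Proposition 1.2, $\rho$ is finitely ramified, so (L) applies to it. The ratios of the eigenvalues of $\rho(\operatorname{Frob}_w)$ are $\gamma_{ij}=\beta_{ij}^{\nu_w}$, and these are therefore algebraic.

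The number $(p^d)^{\nu_w}$ is algebraic too. By Lemma 2.2(1) and purity, $p^d$ and two suitable ratios are multiplicatively independent. So (S) gives $\nu_w\in\mathbb Q_{>0}$ for every $w$.

Next we show that the multiset $\{\gamma_{ij}\}$ is stable under every $\iota\in\operatorname{Gal}(\overline{\mathbb Q}/E)$. (Compare the invariance of trace fields in [Prasad-Rapinchuk].) Let $\rho^\iota$ be the $\ell$-adic companion whose Frobenius polynomials are the $\iota$-conjugates of those of $\rho$. Since all the exponents $\nu$ are rational, at almost every visible place some power of Frobenius has characteristic polynomial over $E$ under $\rho$. So the eigenvalues under $\rho$ and $\rho^\iota$ agree up to roots of unity. These have bounded degree, hence are killed by one integer $N_1$.

By the Chebotarev theorem, $\operatorname{tr}\rho(g^{N_1})=\operatorname{tr}\rho^\iota(g^{N_1})$ for all $g$ in the absolute Galois group of $L(\mu_\ell)$. In a compact $\ell$-adic Lie group the $N_1$-th powers contain an open subgroup. Thus $\rho\simeq\rho^\iota$ on an open normal subgroup, on which $\rho$ is still irreducible. By Schur's lemma $\rho^\iota$ is a twist of $\rho$, which proves the claim.

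Write $\nu_w=s/t$ in lowest terms, and suppose that a prime $n$ divides $t$. Then $n\ne\ell$, and we choose $y$ as in Lemma 2.2(2). A conjugate of $\gamma_{12}$ over $E(\alpha_1,\dots,\alpha_\ell)$ is some $\gamma_{ij}$ with $\beta_{ij}^s=\beta_{12}^s$, so it equals $\gamma_{12}$. Hence $\gamma_{12}$ lies in this field. As $\gamma_{12}^t=\beta_{12}^s$, the number $\beta_{12}$ is an $n$-th power there, a contradiction. So $\nu_w\in\mathbb Z$. By symmetry, $\nu_w=1$.

For large and sufficiently divisible $n$, the number of places of $K$ of norm $p^n$ is asymptotic to $(\log_pq)p^n/n$, and all of them are visible. This determines $q$. The last assertion holds because Frobenius elements at visible places are dense in $\Pi_K$. ∎

## 3. The case of global fields

Let $\sigma:\Pi_K\to\Pi_{K'}$ be an isomorphism. Let $X,X'$ be the smooth projective curves over $\mathbb F_q$ with function fields $K,K'$, and $\operatorname{Fr}$ their $q$-power Frobenius endomorphisms. For a character $\chi$ of finite order of $\Pi_{K\mathbb F_R}$, define $\chi'$ by $\chi=\chi'\sigma$. We regard $\chi$ as a multiplicative function on the effective divisors of $K\mathbb F_Q$, equal to zero on those which meet its ramification locus.

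**Lemma 3.1.** Let $\mathcal X$ be a finite group of such characters. For every effective divisor $A$ of $K\mathbb F_Q$, there is an effective divisor $A'$ of $K'\mathbb F_Q$ of the same degree with $\chi(A)=\chi'(A')$ for all $\chi\in\mathcal X$.

*Proof.* We may take the values to be complex. The places at which some $\chi$ ramifies are visible. They split completely in $K\mathbb F_Q/K\mathbb F_R$ and are matched by Proposition 2.3, so we remove them on both sides. Summing over the remaining places of degree $d$ over $\mathbb F_R$, put
$$a_d(\chi)=d\Big(\sum\chi(v)-\sum\chi'(v')\Big),\qquad S_n(\chi)=\sum_{d\mid n}a_d(\chi^{n/d}).$$
By Weil's theorem, $S_n(\chi)$ is a finite sum of terms $\pm\alpha^n$ with $|\alpha|=R^{1/2}$. Indeed, the contributions of $H^0$, of $H^2$ and of the removed places cancel by Proposition 2.3. Möbius inversion gives $a_d=O(R^{d/2})$.

If $m\mid n$, all places of degree $n$ are visible, so $a_n=0$ and $S_n=O(R^{n/4})$. For a sum of the above form, this forces $S_n=0$ for all multiples $n$ of $m$. By Möbius inversion over $\mathbb F_Q$, the analogues of the $a_d$ for $K\mathbb F_Q$ all vanish. So in each degree, the places on the two sides have the same distribution in the dual group of $\mathcal X$. ∎

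Fix a separating element $u\in K'$, and set $r=(m+1)\deg u$. Fix an effective divisor $D$ on $X$ of degree $>2g(X)$ which avoids the places corresponding to visible poles of $u$. Let $M>\deg u$ be a power of $\ell$, let $R$ be so large that $M\mid Q-1$, and put $N=(Q-1)/M$. Let $i\ge0$.

For $\mu$ with $\mathbb F_R(\mu)=\mathbb F_Q$, consider the character of $\Pi_{\mathbb F_R(u)}$ given on monic polynomials by
$$P\longmapsto P(\mu)^{q^iN}\in\mathbb F_Q.$$
Let $\chi'_\mu$ be its pullback to $K'\mathbb F_R$. Let $W_\mu\subset X(\overline{\mathbb F}_q)$ be the ramification locus of $\chi_\mu=\chi'_\mu\sigma$. Then $\#W_\mu\le r$. We call $\mu$ *admissible* if, in addition, it is not a branch value of $u$ and $W_\mu$ does not meet $D$. All but $O(\sqrt Q)$ elements of $\mathbb F_Q$ are admissible.

Put $V=H^0(X,\mathcal O(2rD))\otimes\mathbb F_Q$. For admissible $\mu$, the reciprocity law gives integers $0<\varepsilon_y<M$ such that
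$$G_\mu(g):=\chi_\mu(\operatorname{div}g+2rD)=\chi_\mu(2rD)\prod_{y\in W_\mu}g(y)^{N\varepsilon_y}\qquad(g\in V),\tag{3.1}$$
where $G_\mu(0)=0$. We set $J_\mu=\{y\in W_\mu: p\nmid\varepsilon_y\}$.

**Lemma 3.2.** Let $h\in H^0(X,\mathcal O(D))\otimes\mathbb F_Q$. There is a set of at most $r^2$ polynomials $P(A,B)$ over $\overline{\mathbb F}_q$, with $\deg_AP\le2mr^2N\deg D$ and $\deg_BP\le r$, which has the following property. If $\mu$ is admissible, $J_\mu\neq\emptyset$ and $h$ is injective on $W_\mu$, then one of them satisfies
$$P(\mu^{q^i},B)=c\prod_{y\in J_\mu}(B-h(y))\quad\text{with }c\ne0.$$

*Proof.* For an effective divisor $A'$ of $K'\mathbb F_Q$, the value $\chi'_\mu(A')$ is a polynomial in $\mu^{q^i}$ of degree at most $mN\deg A'$. By Lemma 3.1, for each fixed $g$ the value $G_\mu(g)$ is a polynomial in $\mu^{q^i}$ of degree at most $2mrN\deg D$.

Taking $g$ constant in (3.1), we get $\sum N\varepsilon_y=j(Q-1)$ with $1\le j\le r$. We construct one polynomial for each value of $j$ and of $s=\#J_\mu$.

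By Riemann–Roch, $V$ surjects onto the product of the residue fields of $K\mathbb F_Q$ at $W_\mu$. The ring of $\overline{\mathbb F}_q$-valued functions on this product is generated by the evaluations $T_y$, subject to the relations $T_y^Q=T_{y^Q}$. Here $y^Q$ is the Frobenius conjugate of $y$ over $\mathbb F_Q$. The monomials with all exponents $<Q$ form a basis, and the relations lower degrees. So none of these monomials agrees on $V$ with a polynomial of smaller degree.

Hence there is a linear form $\Lambda$ on the functions $V\to\overline{\mathbb F}_q$ which kills all polynomials of degree $\le j(Q-1)-2$, but none of the finitely many monomials $G_\mu/T_y$ of degree $j(Q-1)-1$. For $0\le n\le2r$, expansion of (3.1) gives
$$b_n:=\Lambda\big(g\mapsto G_\mu(g+h^n)-G_\mu(g)\big)=\sum_{y\in J_\mu}a_yh(y)^n,$$
where $a_y=N\varepsilon_y\Lambda(G_\mu/T_y)\ne0$. Each $b_n$ is a polynomial in $\mu^{q^i}$ of degree at most $2mrN\deg D$.

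Let $P$ be the determinant with rows $(b_n,\dots,b_{n+s})$ for $0\le n<s$, followed by $(1,B,\dots,B^s)$. Vandermonde's formula gives the required identity, with $c$ equal to $\prod a_y$ times the square of the Vandermonde determinant of the $h(y)$. ∎

We say that a geometric point of $X'\times X$ is *matched* if its two components lie over corresponding visible places of $K'$ and $K$.

**Proposition 3.3.** There are an irreducible curve $Y\subset(X'\times X)_{\overline{\mathbb F}_q}$ dominating both factors, and $c>0$, such that $Y$ contains at least $cQ$ matched $\mathbb F_Q$-points for infinitely many $R$.

*Proof.* Choose a cyclic extension $K_1/K$ of degree $\ell$, with group $\Gamma$, whose set $S$ of geometric branch points is large. The required size depends only on $X,X',u,D$ and appears in Step 3. Let $X_1,X_1'$ be the curves of $K_1,K_1'$. The branch locus $S'$ of $X'_1\to X'$ has $\#S'=\#S$.

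Choose a separating element $u_1\in K_1'\setminus K'$. We apply the preceding construction also to $K_1$ and $u_1$, with the same $M,R,i$, and mark its objects with the index $1$. The constants $c_1,c_2,C$ below are independent of $M$ and $R$.

*Step 1: choice of points.* Take $x_1'\in X_1'(\mathbb F_Q)$, with image $x'\notin S'$, such that $\mu=u(x')$ and $\mu_1=u_1(x_1')$ are admissible. There are $Q-o(Q)$ such points. Each lies over a place of $K_1'\mathbb F_R$ of degree $m$. Assign to $x_1'$, injectively, a point $x_1\in X_1(\mathbb F_Q)$ over the corresponding place, and let $x\in X(\mathbb F_Q)$ be its image.

The functions $u-\mu$ and $u_1-\mu_1$ are both uniformizers at $x_1'$. So the two characters agree on inertia there, and $\varepsilon_x=\varepsilon_{x_1}$. This exponent is prime to $\ell$. Replacing $i$ by $i+1$ multiplies it by $q$ modulo $M$.

For large $M$, each orbit of $q$ in $(\mathbb Z/M)^\times$ is a union of residue classes modulo a proper divisor of $M$. At least a third of its least positive representatives are therefore prime to $p$. So we can choose $i$ such that $x\in J_\mu$ and $x_1\in J_{\mu_1}$ for a third of our points.

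Let $1\ne\gamma\in\Gamma$. If $\gamma x_1\in W_{\mu_1}$, then $u_1(\gamma x_1')$ is $\infty$ or $u_1(x_1')^{R^j}$ with $0\le j<m$. This happens for only $O(R^{m-1})$ points. We discard these points, and those for which $\Gamma x_1$ meets $D_1$.

Since $D$ and $D_1$ are very ample, a random $h$ or $h_1$ takes equal values at two given points with probability at most $1/Q$. So we can choose $h,h_1$ which are injective on $W_\mu$ and on $W_{\mu_1}\cup\Gamma x_1$, respectively, with $O(1)$ exceptions.

Lemma 3.2 now gives nonzero polynomials $P,P_1$ and a set $T$ of at least $c_1Q$ points $(\operatorname{Fr}^ix_1',x_1)$ with these properties:

- both projections are injective on $T$;
- $P(u,h)$ and $P_1(u_1,h_1)$ vanish on $T$;
- $P_1(u_1,h_1)$ is finite and nonzero on $(1\times\gamma)T$ for $\gamma\ne1$.

*Step 2: a curve through many points.* The two functions are sections of a very ample bundle $\mathcal L'\boxtimes\mathcal L$ on $X_1'\times X_1$, with $\deg\mathcal L'=O(N)$ and $\deg\mathcal L=O(1)$. By Bézout's theorem, their common zero set has at most $CQ/M$ irreducible components. A component which is a point or a fibre contains at most one point of $T$. There are at most $\deg\mathcal L$ other components.

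Fix $M$ with $C/M<c_1/2$. For every large $R$, some component $Y_1$ dominates both factors and contains $c_2Q$ points of $T$. By Step 1,
$$(1\times\gamma)Y_1\ne Y_1\qquad(\gamma\ne1).\tag{3.2}$$
Its image $Y\subset X'\times X$ lies in the zero set of $P(u,h)$. So $Y$ has degree at most $e=r\deg D$ over $X'$.

*Step 3: finiteness.* Let $\pi',\pi$ be the projections from the normalization $\widetilde Y$ of $Y$, and let $\delta$ be the separable degree of $\pi$. The Galois group of $Y_1\to Y$ is the stabilizer of $Y_1$ in $\Gamma\times\Gamma$. By (3.2), $K_1\subset\overline{\mathbb F}_q(Y)K_1'$. Hence $\ell$ divides the ramification index of $\pi$ at every point of $\pi^{-1}(S)\setminus\pi'^{-1}(S')$.

It follows that $\#\pi^{-1}(S)\le(e+\delta/2)\#S$. The Riemann–Hurwitz formula gives
$$2g(\widetilde Y)-2\ge-2\delta+(\delta/2-e)\#S.$$
Castelnuovo's inequality ([Stichtenoth], Theorem 3.11.3), applied to $\pi'$ and the separable part of $\pi$, gives
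$$g(\widetilde Y)\le e\,g(X')+\delta\,g(X)+e\delta.$$
If $\#S$ is large in terms of $e$, $g(X)$ and $g(X')$, these inequalities imply $\delta\le4e$.

Write $\pi=\operatorname{Fr}^b\pi_0$, where $\pi_0$ has inseparable degree $<q$, and replace $Y$ by the image of $(\pi',\pi_0)$. Matched $\mathbb F_Q$-points go to matched $\mathbb F_Q$-points. Now the two degrees of $Y$ and the genus of $\widetilde Y$ are bounded independently of $S$ and $R$.

So there is $C_0$, independent of $S$ and $R$, which bounds both the number of branch points of the separable part of $\pi_0$ and the number of common points of two distinct curves with these degrees. Then $Y$ contains at least $\#S-C_0$ points of $S'\times S$. If $\#S>2C_0$, the curve $Y$ is determined by its intersection with the finite set $S'\times S$. Thus one curve occurs for infinitely many $R$. ∎

**Lemma 3.4.** Let $a,b:K\to L$ be embeddings of global function fields. Suppose that $a^{-1}(w)=b^{-1}(w)$ for almost all places $w$ of $L$ with $a^{-1}(w)$ visible. Then $b=\Phi^ja$ for some $j\in\mathbb Z$.

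*Proof.* Regard the curves as schemes over $\mathbb F_p$, and take $n$ large and sufficiently divisible. At least $p^n/2$ of the $\mathbb F_{p^n}$-points $z$ of the curve of $L$ have image under $a$ of exact degree $n$. For almost all of them, the image under $b$ is the $p^j$-th power of the image under $a$, with $|j|\le n/2$. If $b\ne\Phi^ja$, this happens for only $O(p^{|j|})$ points $z$. If that were so for all $j$, the total would be $O(p^{n/2})$. ∎

**Theorem 3.5.** Every isomorphism $\sigma:\Pi_K\to\Pi_{K'}$ is induced by an isomorphism $\Omega_{K'}\to\Omega_K$, unique up to a power of $\Phi$.

*Proof.* As in the construction of the field isomorphism in [Shimizu1], we compare characters over a common extension, using a set of places of positive density. The curve $Y$ of Proposition 3.3 is defined over some $\mathbb F_{Q_0}$ in our sequence, since distinct conjugates of $Y$ have boundedly many common points. Let $L\supset K,K'$ be its function field over $\mathbb F_{Q_0}$.

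For $\chi\in H^1(\Pi_K)$, the class $\chi|_L-\chi'|_L$ vanishes on the Frobenius elements of almost all matched $\mathbb F_Q$-points. If $n$ such classes are geometrically independent, they define a geometrically connected cover with at least $\ell^n(cQ-O(1))$ points over $\mathbb F_Q$. By Weil's bound, $\ell^n\le1/c$. So all these classes are unramified outside one finite set of places of $L$.

Consequently, for almost all places $w$ of $L$ and for every $\chi$, the class $\chi$ ramifies at $w|_K$ if and only if $\chi'$ ramifies at $w|_{K'}$. By Grunwald–Wang, if one of $w|_K,w|_{K'}$ is visible, then so is the other, and they correspond.

Let $L^+\supset L$ be a finite normal extension of $K$, and $\iota\in\operatorname{Aut}(L^+/K)$. By Lemma 3.4, $\iota|_{K'}$ is a power of $\Phi$. Comparing degrees shows that it is the identity. Hence $K'\subset K^{\rm pf}$, and by symmetry $K'^{\rm pf}=K^{\rm pf}$.

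Apply this to each finite Galois layer $K_1/K$. We obtain $\psi:K_1'^{\rm pf}\to K_1^{\rm pf}$ inducing the local correspondence at almost all visible places. By Lemma 3.4, $\psi$ is unique up to a power of $\Phi$. So $g\psi\sigma(g)^{-1}=\Phi^{n(g)}\psi$ for a homomorphism $n:\operatorname{Gal}(K_1/K)\to\mathbb Z$, which must be zero. Normalized to agree on $K'$, these maps glue to an isomorphism inducing $\sigma$.

Any isomorphism inducing $\sigma$ induces the local correspondence, so uniqueness also follows from Lemma 3.4. ∎

## 4. Recovering the one-variable subfields

Let $F$ be a function field. A *curve subfield* of $F$ is a subfield $K$ of transcendence degree one which is algebraically closed in $F$. The map $\Pi_F\to\Pi_K$ is then surjective. Its kernel $N_K$ is the image of the absolute Galois group of $FK^{\rm sep}$. The next proposition is an analogue of the Siu–Beauville theorem on surjections onto surface groups.

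**Proposition 4.1.** Let $K'$ be a global function field and $\alpha:\Pi_F\to\Pi_{K'}$ a surjection. There is a unique curve subfield $K\subset F$ with $\alpha(N_K)=1$.

*Proof.* We may assume that $F$ is not global. Fix a normal projective model $Z$ of $F$. We call a prime divisor $v$ of $Z$ *active* if $\alpha(I_v)\ne1$. There are infinitely many active divisors. Otherwise, by purity, the infinite group $H^1(\Pi_{K'})$ would embed in the finite group $H^1$ of a smooth open subset of $Z$.

If $v$ is active, then $\alpha(I_v)\simeq\mathbb Z_\ell$. The group $D_v$ acts on it through the cyclotomic character of the residue field, which has infinite image. So $\alpha(I_v)$ lies in a subgroup $\mathbb Z_\ell\rtimes\mathbb Z_\ell$. By Lemma 1.1(2),(3),
$$\alpha(D_v)\subset D_w\quad\text{for some place }w\text{ of }K'^{(\ell)}.\tag{4.1}$$

Choose $\chi_1,\chi_2\in H^1(\Pi_{K'})$ with nonempty disjoint ramification loci, and let $L'/K'$ be defined by $\chi_1+\chi_2$. Let $k'$ be the constant field of $K'^{(\ell)}$. Then $\chi_1$ is nonzero and everywhere unramified over $L'k'$. The cohomology of a smooth projective curve over $\overline{k'}$ is torsion free, and $[\overline{k'}:k']$ is prime to $\ell$. So $\chi_1$ lifts to a nonzero everywhere unramified homomorphism
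$$\xi:\operatorname{Gal}(K'^{(\ell)}/L'k')\to\mathbb Z_\ell.$$
Over $L'k'$ the decomposition groups equal the inertia groups, so $\xi$ kills them all.

Define $L$ by $\Pi_L=\alpha^{-1}(\Pi_{L'})$. Let $U$ be the smooth locus of the normalization of $Z$ in $L\bar k$, and $U\to A$ the Albanese map. The complement of $U$ has codimension at least two. Hence Kummer theory and the duality between the Picard and Albanese varieties [Lang] give $H^1(U,\mathbb Q_\ell)=H^1(A,\mathbb Q_\ell)$.

A $\mathbb Z_\ell$-extension of $L$ is unramified at prime divisors, because of the cyclotomic action on inertia. Also, Frobenius has no eigenvalue $1$ on $H^1(A,\mathbb Q_\ell)$. So $Lk$ is the only $\mathbb Z_\ell$-extension of $L$, and $\xi\alpha$ is a nonzero homomorphism on $\operatorname{Gal}(F^{(\ell)}/Lk)$. By (4.1), it kills the decomposition groups above active divisors. In particular it is unramified on $U$, and defines a nonzero linear form on $T_\ell A$.

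Let $B\subset A$ be the abelian subvariety generated by the differences of points lying on a common prime divisor of $U$ above an active divisor. The linear form kills $T_\ell B$, so $B\ne A$. The map $U\to A/B$ is nonconstant and contracts infinitely many divisors to points. Its image is therefore a curve.

Thus some nonconstant element of $L\bar k$ is constant on almost all divisors above active ones. The same holds for its conjugates over $F$, hence for the coefficients of its minimal polynomial. We obtain a nonconstant $f\in F$ which is constant on almost all active divisors. Let $K$ be the curve subfield containing $f$.

Take a smooth open subset of $Z$ on which $f$ is regular and which omits the exceptional divisors. Its generic fibre $Z_\eta$ under $f$ is a regular $K$-variety without active divisors. By purity, $\alpha$ factors through $\pi_1(Z_\eta)$. So $\alpha(N_K)$ is a pro-$\ell$ quotient of $\pi_1(Z_\eta\otimes_KK^{\rm sep})$, and is finitely generated. It is trivial by Lemma 1.1(4).

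Finally, if $\alpha(N_K)=1$, then every active valuation is nontrivial on $K$. So each element of $K$ is constant on almost all active divisors. Two algebraically independent functions are both constant on only finitely many divisors of $Z$. This proves uniqueness. ∎

**Corollary 4.2.** Let $F,F'$ be function fields and $\sigma:\Pi_F\to\Pi_{F'}$ an isomorphism. There is a bijection $K\mapsto K'$ between curve subfields with $\sigma(N_K)=N_{K'}$. The resulting map $\Pi_K\to\Pi_{K'}$ is induced by an isomorphism $\tau_K:\Omega_{K'}\to\Omega_K$, unique up to a power of $\Phi$.

*Proof.* Given $K'$, Proposition 4.1 gives $K\subset F$ and then $K''\subset F'$ with $N_{K''}\subset\sigma(N_K)\subset N_{K'}$. By uniqueness, $K''=K'$. The rest follows by symmetry and Theorem 3.5. ∎

## 5. Recovering the addition

We keep the notation of Corollary 4.2, and apply it to all finite layers of $F^{(\ell)}/F$. Enlarging the layer changes neither $\Omega_K$ nor the class of $\tau_K$ modulo powers of $\Phi$. Every nonconstant element of $\Omega_F$ lies in exactly one of the fields $\Omega_K$.

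Fix a curve subfield $K_0\subset F$, and identify the constant fields of $\Omega_{F'}$ and $\Omega_F$ by $\tau_{K_0}$. Each $\tau_K$ then restricts to an automorphism of $k$. We shall show that the $\tau_K$ fit together.

**Lemma 5.1.** Let $Z$ be a geometrically integral affine variety of dimension $d$ over $\mathbb F_q$, with regular functions $g_1,\dots,g_b$, and let $c>0$. Suppose that for infinitely many powers $Q=p^n$ of $q$ there are integers $e_j$, depending on $Q$, such that
$$\sum_jg_j(x)^{p^{e_j}}=0$$
for at least $cQ^d$ points $x\in Z(\mathbb F_Q)$. After passing to a subsequence, the indices are partitioned into blocks with the following properties.

1. Within a block, each $e_j-e_i$ is congruent modulo $n$ to a fixed integer $e_{ji}$. Between different blocks, its distance from $n\mathbb Z$ tends to infinity.
2. For each $i$, the sum of the $g_j^{p^{e_{ji}}}$ over the block of $i$ is constant.

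*Proof.* Property (1) is obtained by passing to a subsequence. Combine each block into one regular function, and suppose that some of these, say $h_1,\dots,h_s$, are nonconstant. After applying a power of Frobenius and reordering, the equation becomes $\sum h_j(x)^{p^{a_j}}=\text{const}$, where $0=a_1<\dots<a_s<n$ and all the gaps tend to infinity.

This equation has degree $O(p^{a_s})=o(Q)$. Unless it holds identically, it has $o(Q^d)$ solutions. So it holds identically. If $s=1$, then $h_1$ is constant. If $s>1$, then $h_1$ is a $p^{a_2}$-th power with $a_2$ unbounded, and again it is constant. This is a contradiction. ∎

Let $\Delta=\operatorname{Gal}(k(\mu_\ell)/k)$, which equals $\operatorname{Gal}(\mathbb F_Q/\mathbb F_R)$ for every $R$. Let $\omega:\Delta\to\mathbb F_\ell^\times$ be its action on $\mu_\ell$. Fix a finite subfield $k_0\subset k$, and set
$$\mathcal G=\ker\big(GL_2(k_0[\Delta])\to GL_2(k_0)\big),$$
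where the map is the augmentation. If $k_0\subset\mathbb F_R$, this finite group acts $\mathbb F_R$-linearly on $\mathbb F_Q^2$. The action is faithful by the normal basis theorem.

Let $\Sigma$ be a set of pairwise linearly independent linear forms on $k_0^2$. For distinct $s,t\in\Sigma$, let $\Delta_{st}\simeq\Delta\times\Delta$ be the subgroup of $\mathcal G$ which acts separately on the two coordinates $s$ and $t$. Put $\omega(\delta_1,\delta_2)=\omega(\delta_1\delta_2)$.

**Definition 5.2.** A *relation* for $\Sigma$ is a family of functions $c_{st}:\mathcal G\to\mathbb F_\ell$, for $s\ne t$, such that
$$c_{ts}=-c_{st},\qquad c_{st}(\gamma g)=\omega(\gamma)^{-1}c_{st}(g)\ \ (\gamma\in\Delta_{st}),\qquad\sum_{t\ne s}c_{st}=0\ \ (s\in\Sigma).$$
A pair $\{s,t\}$ *occurs* if $c_{st}\ne0$ for some relation.

For $m=1$ and $\#\Sigma=3$, this amounts to the Steinberg relation.

**Lemma 5.3.** If $\#\Sigma\ge2m^2+2$, then some pair occurs. If moreover $\Sigma$ represents all of $\mathbb P^1(k_0)$, then every pair occurs.

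*Proof.* Put $n=\#\Sigma$. The first two conditions define a space of dimension $\binom n2\#\mathcal G/m^2$. The third imposes at most $n\,\#\mathcal G$ linear equations, which is fewer. For the second assertion, note that $GL_2(k_0)$ normalizes $\mathcal G$ and is doubly transitive on $\mathbb P^1(k_0)$. ∎

Let $z_1,z_2\in F'^{(\ell)}$ be algebraically independent. For $s\in\Sigma$, put $z_s=s(z_1,z_2)$. Let $\tau_s$ be one of the maps $\tau_K$ defined at $z_s$, and put $f_s=\tau_s(z_s)$. Any two of the $f_s$ are algebraically independent, since they lie in different fields $\Omega_K$.

**Proposition 5.4.** Suppose that $\{s,t\}$ occurs.

1. The maps $\tau_s|_k$ and $\tau_t|_k$ differ by an integral power of $\Phi$.
2. If all the $\tau_r$ ($r\in\Sigma$) are the identity on $k$, then there is $r=\alpha s+\beta t\in\Sigma\setminus\{s,t\}$ with $f_r=\alpha f_s+\beta f_t$.

*Proof.* After passing to finite layers and to a finite purely inseparable extension of $F$, we may assume that $k_0\subset F$, $z_1,z_2\in F'$, and all $f_r\in F$. Right translation by $\mathcal G$ preserves relations, so we fix one with $c_{st}(1)\ne0$.

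*Step 1: an identity of cup products.* Fix $\mu_\ell\simeq\mathbb F_\ell$, and write $(z)$ for the Kummer class of $z$. For nonconstant $z\in F'$ and $a\in k(\mu_\ell)$, the class
$$[z,a]=m^{-1}\sum_{\delta\in\Delta}\omega(\delta)^{-1}(z-\delta a)$$
is $\Delta$-invariant. So it descends to $H^1(F'k)$, and it comes from $k(z)$. We claim that for every $P\in\mathbb F_Q^2$,
$$\sum_{\{r,r'\}\subset\Sigma}\ \sum_{g\in\mathcal G}c_{rr'}(g)\,[z_r,r(gP)]\cup[z_{r'},r'(gP)]=0\tag{5.1}$$
in $H^2(\operatorname{Gal}(F'^{(\ell)}/F'k))$.

This group injects into $H^2(F'k)$, hence into $H^2(F'\bar k)$. It therefore suffices to work over $\bar k(z_1,z_2)$. By the second condition of Definition 5.2, the sum is unchanged if each $[z,a]$ is replaced by $(z-a)$.

Consider the residue along a line $z_r=a$ in $\mathbb A^2$. The terms belonging to a given $g$ with $r(gP)=a$ contribute $\prod_{r'}(z_{r'}-r'(gP))^{c_{rr'}(g)}$. The linear functions in this product are proportional on the line, and the exponents sum to zero. So all residues on $\mathbb A^2$ vanish. Since $\operatorname{Br}(\mathbb A^2_{\bar k})[\ell]=0$, this proves (5.1).

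Extend $\tau_r|_k$ to $\bar k$, and choose an integer $n_r$, depending on $R$, such that the extension acts on $\mathbb F_Q$ as $\Phi^{n_r}$. In case (2), take $n_r=0$. For $a\in\mathbb F_Q$, the class $\sigma^*[z_r,a]$ is $[f_r,a^{p^{n_r}}]$ times a nonzero scalar independent of $a$. Thus (5.1) pulls back to an identity in $H^2(F\bar k)$.

*Step 2: evaluation at a point.* Let $Z$ be a smooth affine model of $F$, of dimension $d$, on which all $f_r$ are regular. Complete $f_s,f_t$ to a transcendence basis. Shrink $Z$ so that the resulting map to $\mathbb A^d$ is a finite radicial surjection followed by an étale map.

For $x\in Z(\mathbb F_Q)$, let $F_x$ be the fraction field of the strict henselization at $x$. Units at $x$ have trivial Kummer class in $F_x$. On the other hand,
$$(f_s-f_s(x))\cup(f_t-f_t(x))\ne0\quad\text{in }H^2(F_x).$$
Indeed, on the étale model these functions belong to a regular system of parameters, and purely inseparable extensions do not change cohomology.

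Put $a_r=f_r(x)^{p^{-n_r}}$, and define $P$ by $s(P)=a_s$ and $t(P)=a_t$. The fixed points of a nontrivial element of $\mathcal G$ form a proper $\mathbb F_R$-subspace of $\mathbb F_Q^2$. So $P$ has trivial stabilizer for all but $O(Q^d/R)$ points $x$.

For such an $x$, restrict the pullback of (5.1) to $F_x$. The term $(\{r,r'\},g)$ vanishes unless $r(gP)\in\Delta a_r$ and $r'(gP)\in\Delta a_{r'}$. For the pair $\{s,t\}$, this means $g\in\Delta_{st}$. These $m^2$ terms are equal and nonzero, so their sum is nonzero.

Hence a term of some other pair $\{r,r'\}$ survives, and we may assume $r\notin\{s,t\}$. Multiplying $g$ by an element of $\Delta_{rr'}$, we get $a_r=r(gP)$. Write $r=\alpha s+\beta t$. Since $g$ has augmentation $1$, this equation has the form
$$a_r=\sum_{j=0}^{m-1}\big(\alpha_ja_s^{R^j}+\beta_ja_t^{R^j}\big),\qquad\sum\alpha_j=\alpha,\quad\sum\beta_j=\beta,\tag{5.2}$$
where $\alpha_j,\beta_j\in k_0$ depend only on $r$ and $g$.

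*Step 3: from points to functions.* There are finitely many pairs $(r,g)$. By the Lang–Weil estimate, one equation (5.2) holds at $cQ^d$ points for infinitely many $R$, with $c>0$. After passing to a subsequence, Lemma 5.1 applies. Its terms are $-f_r$ and the nonzero multiples of $f_s,f_t$ coming from (5.2), with exponents
$$-n_r,\qquad-n_s+j\log_pR,\qquad-n_t+j\log_pR.$$
No block contains two multiples of the same function, because their exponents are far apart modulo $\log_pQ$. No block has only one or two terms, because the three functions are pairwise algebraically independent. So there is a single block, with exactly three terms.

In particular, $n_s-n_t$ is congruent to a fixed integer modulo $\log_pR$ for infinitely many $R$. This proves (1). In case (2), the three exponents can lie in one block only for $j=0$. Then $f_r-\alpha f_s-\beta f_t$ is constant, and it vanishes at some point. ∎

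By Lemma 5.3 and Proposition 5.4(1), each $\tau_K$ can be normalized to be the identity on $k$. The normalization is unique, since $k$ is infinite. The normalized maps define a bijection
$$\tau:\Omega_{F'}\to\Omega_F.$$

**Proposition 5.5.** The map $\tau$ is an isomorphism of fields.

*Proof.* It respects inverses, $\Phi$, multiplication by $k$, and sums of algebraically dependent elements. For additivity, it suffices to show that $\tau$ is linear on $kz_1+kz_2$ whenever $z_1,z_2\in F'^{(\ell)}$ are algebraically independent.

Let $\mathbf P$ be the set of one-dimensional subspaces of $kz_1+kz_2$. Two distinct elements $s,t\in\mathbf P$ determine a linear map which agrees with $\tau$ on both. Let $L(s,t)\subset\mathbf P$ be the set on which this map agrees with $\tau$, and call it a *line*. Two distinct lines have at most one common point.

Every line is infinite. Indeed, fix $k_0$ with $\#k_0>2m^2$, and generators $z,z'$ of $s,t$. For $\lambda\in k^\times$, apply Lemma 5.3 and Proposition 5.4(2) to $z,\lambda z'$ and $\mathbb P^1(k_0)$. We find that $L(s,t)$ contains the span of $z+\lambda\nu z'$ for some $\nu\in k_0^\times$, and $k^\times/k_0^\times$ is infinite.

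By the same two results, any $2m^2+2$ points of $\mathbf P$ include three on a line. So a maximal subset with no three points on a line is finite. The finitely many lines joining its points cover $\mathbf P$. Every line, being infinite, is one of these.

If some line missed a point, the lines joining that point to it would be infinite in number. Therefore $\mathbf P$ is a single line, and $\tau$ is additive.

Hua's identity $x^2y=x-(x^{-1}+(y^{-1}-x)^{-1})^{-1}$ now gives $\tau(x^2y)=\tau(x)^2\tau(y)$. A perfect field is additively generated by its squares, so $\tau$ is multiplicative. ∎

## 6. Main results

**Theorem 6.1.** Let $F,F'$ be infinite finitely generated fields of positive characteristic, and $\ell$ a prime different from both characteristics. Every isomorphism $\sigma:\Pi_F\to\Pi_{F'}$ is induced by a field isomorphism
$$\tau:(F'^{(\ell)})^{\rm pf}\to(F^{(\ell)})^{\rm pf},$$
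unique up to a power of Frobenius. In particular, $\tau(F'^{\rm pf})=F^{\rm pf}$.

*Proof.* Let $\tau$ be as in Proposition 5.5. Let $K$ be a curve subfield of a finite Galois layer of $F^{(\ell)}/F$, and $g\in\Pi_F$. The map $g\tau_K\sigma(g)^{-1}$ induces the isomorphism attached to $gK$ in Corollary 4.2. It is the identity on $k$, because $\tau_{K_0}$ is equivariant. So it equals $\tau_{gK}$. Thus $\tau$ induces $\sigma$. Taking invariants gives the last assertion.

Any other isomorphism inducing $\sigma$ carries $\Omega_{K'}$ to $\Omega_K$, by the uniqueness in Proposition 4.1. There it equals $\Phi^{n_K}\tau_K$ for some integer $n_K$. Restriction to $k$ shows that $n_K$ is independent of $K$. ∎

**Remark 6.2.** The condition on $\ell$ is necessary. For every infinite finitely generated field of characteristic $p$, the maximal pro-$p$ Galois group is free of countably infinite rank.

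A field is *$\ell$-closed* if it has no cyclic extension of degree $\ell$.

**Corollary 6.3.** With $F,F',\ell$ as in Theorem 6.1, let $M/F$ and $M'/F'$ be Galois extensions with $M,M'$ both $\ell$-closed. Every isomorphism $\sigma:\operatorname{Gal}(M/F)\to\operatorname{Gal}(M'/F')$ is induced by an isomorphism $M'^{\rm pf}\to M^{\rm pf}$, unique up to a power of Frobenius.

*Proof.* For a finite Galois subextension $L/F$, the maximal pro-$\ell$ quotient of $\operatorname{Gal}(M/L)$ is $\Pi_L$. Theorem 6.1 gives $\tau_L:\Omega_{L'}\to\Omega_L$. By uniqueness, $g\tau_L\sigma(g)^{-1}=\Phi^{n(g)}\tau_L$ for a homomorphism $n:\operatorname{Gal}(L/F)\to\mathbb Z$, which is zero. Hence $\tau_L$ restricts to the corresponding map for every smaller $L$, up to a power of $\Phi$. Normalized to agree on $F'$, these maps glue. Uniqueness follows from that of the $\tau_L$. ∎

This applies to the maximal pro-$\Sigma$ extensions of $F$ and of $F\overline{\mathbb F}_p$, for any set $\Sigma$ of primes containing $\ell$.

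**Corollary 6.4.** Two infinite finitely generated fields of positive characteristic have isomorphic perfect closures if and only if the maximal pronilpotent quotients of their absolute Galois groups are isomorphic.

*Proof.* Apply Theorem 6.1 to a prime $\ell$ different from both characteristics. The converse is clear. ∎
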